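# Every Polish group is the automorphism group of a II₁ factor modulo its approximately inner automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Polish group is isomorphic to $\operatorname{Aut}(M)/\overline{\operatorname{Inn}(M)}$ for a separable II₁ factor $M$. The closure cannot be omitted: for a full II₁ factor, $\operatorname{Out}(M)$ embeds locally uniformly into Hilbert space, so not every Polish group is an outer automorphism group. We also enlarge the class of groups known to equal $\operatorname{Out}(M)$ with $M$ full. The new class contains groups without nontrivial unitary representations.

## 1. Introduction

All von Neumann algebras have separable predual and a fixed faithful normal tracial state $\tau$. Automorphisms and isomorphisms preserve $\tau$. We give $\operatorname{Aut}(M)$ the topology of pointwise $\|\cdot\|_2$-convergence. The largest Hausdorff quotient of $\operatorname{Out}(M)$ is the Polish group
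$$\overline{\operatorname{Out}}(M)=\operatorname{Aut}(M)/\overline{\operatorname{Inn}(M)}.$$
It equals $\operatorname{Out}(M)$ exactly when the II₁ factor $M$ is full.

**Previous results.** The realization problem asks which Polish groups are outer automorphism groups of full II₁ factors.

- Ioana, Peterson and Popa [IPP] realized the compact abelian groups, and Falguières and Vaes [FV] all compact groups.
- Deprez [De] and Popa and Vaes [PV] realized the *centralizer groups*, meaning centralizers of ergodic probability measure preserving actions. These include the closed subgroups of $S_\infty$.
- Vaes [Va] proved that all locally compact second countable groups are centralizer groups. Novac and Vaes [NV] (December 2026) describe this as the state of the art and prove a type III₁ analogue.

All these groups are closed subgroups of $\mathcal U(\ell^2)$.

**New results.** The first theorem has no hypothesis on the group.

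**Theorem A.** For every Polish group $G$ there is a II₁ factor $M$ with $\overline{\operatorname{Out}}(M)\cong G$ as topological groups.

The second concerns full factors. Its case $D=\{e\}$ contains the realization results listed above.

**Theorem B.** Let $K$ be a centralizer group, or more generally a symmetry group (Definition 4.1). Let $D$ be a discrete normal subgroup that is either abelian, or ICC with the Haagerup property. Then $K/D\cong\operatorname{Out}(M)$ for a full II₁ factor $M$.

In particular, there is a full II₁ factor whose outer automorphism group is nontrivial and has no nontrivial continuous unitary representation. This group is not a centralizer group.

The third shows that the factor in Theorem A cannot in general be full.

**Theorem C.** If $M$ is a full II₁ factor, some identity neighbourhood in $\operatorname{Out}(M)$, with the left uniformity, is uniformly homeomorphic to a subset of Hilbert space.

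Consequently, no Polish group containing the additive group of $c_0$ is topologically isomorphic to $\operatorname{Out}(M)$ for a II₁ factor $M$. This applies to $c_0$ and to every universal Polish group.

The proof of Theorem A also gives the following.

**Corollary D.** Every Polish group is a topological quotient of a closed subgroup of $\mathcal U(\ell^2)$. This subgroup can be chosen isomorphic to $\operatorname{Out}(M)$ for a full II₁ factor $M$.

The first assertion answers a question of Kechris. The abelian case is due to Gao and Pestov [GP], and I know of no earlier proof in general. We do not obtain a complete characterization of the groups $\operatorname{Out}(M)$ for full $M$.

**Method.** We write $G=K/\overline D$ with $D$ a countable normal subgroup of $K$, using a CAT(0) cube complex (§5). We then build a factor on which $K$ acts, $D$ acts by inner automorphisms, and every automorphism is an element of $K$ times an approximately inner one (§§3–4). The use of property (T) in amalgamated free products comes from [IPP, FV]. Encoding a structure by commuting automorphisms follows [De, PV, Va]. The independent §6 uses Connes' spectral gap theorem, in the spirit of work of Jones and of Marrakchi on the topology of $\operatorname{Out}(M)$.

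## 2. Quoted results

We use Popa's notation $Q\prec_M N$. It means that there are a unital normal homomorphism $\psi:Q\to pM_n(N)p$ and a nonzero partial isometry $v\in 1_QM_{1,n}(M)p$ with $xv=v\psi(x)$. Equivalently, $1_QL^2(M)$ has a nonzero $Q$-$N$-subbimodule of finite right dimension.

**(Q1)** [Co, Theorem 2.1] If $M$ is a full II₁ factor, there are finitely many unitaries $u_i$ and $\kappa>0$ such that $\sum_i\|[u_i,\xi]\|_2^2\ge\kappa\|\xi-\tau(\xi)\|_2^2$ for all $\xi\in L^2(M)$.

**(Q2)** [Co, Theorem 3.1] An automorphism $\alpha$ of a II₁ factor $M$ is approximately inner if, for all unitaries $w_1,\dots,w_m\in M$ and $\varepsilon>0$, some unit vector $c\in L^2(M)$ satisfies $\|c\alpha(w_j)-w_jc\|_2<\varepsilon$ for all $j$.

**(Q3)** [CIOS, §2.2] There is a continuum of ICC property (T) groups whose II₁ factors are pairwise nonisomorphic and have trivial outer automorphism group and trivial fundamental group.

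**(Q4)** [Po] Every II₁ factor $P$ contains a hyperfinite II₁ subfactor $R$ such that $L^2(P)\ominus L^2(R)$ is a multiple of the coarse $R$-bimodule.

**(Q5)** [IPP]; see also [Ho, Theorems 4.6 and 5.6]. Let $M=M_1*_{M_0}M_2$.

- (a) A II₁ subfactor $Q\subset M$ with property (T) satisfies $Q\prec_M M_1$ or $Q\prec_M M_2$. If $M$ is a factor, this extends to subfactors of corners by amplification.
- (b) Let $Q\subset pM_n(M_1)p$ with $Q\not\prec M_0$ inside $M_n(M_1)$. Every $Q$-$M_1$-subbimodule of $p(\mathbb C^n\otimes L^2M)$ that is finitely generated over $M_1$ lies in $p(\mathbb C^n\otimes L^2M_1)$. In particular, $Q'\cap pM_n(M)p\subset pM_n(M_1)p$.

We also use two standard facts on Polish groups. A continuous bijective homomorphism is a homeomorphism. A continuous homomorphism from a dense subgroup into a Polish group extends continuously.

## 3. Making a structure rigid

A *structure* on $B$ is a countable family $\mathcal T$ of isomorphisms $\theta:B_\theta\to\theta(B_\theta)$ between unital von Neumann subalgebras of $B$. Let $\operatorname{Aut}(B,\mathcal T)$ be the closed group of all $\beta\in\operatorname{Aut}(B)$ such that, for every $\theta$, we have $\beta(B_\theta)=B_\theta$ and $\beta\theta=\theta\beta$ on $B_\theta$. To *mark* a subalgebra is to include its identity map in $\mathcal T$.

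**Proposition 3.1.** Let $C\subset B$ with $C\cap B'=\mathbb C$. Suppose that $C$ has the Haagerup property and is either a factor or abelian. Let $\mathcal T$ be a structure that marks $C$ and whose members are all defined on $C$ and fix it pointwise.

Then there is a II₁ factor $M$, generated by $B$ and a subalgebra $\tilde P$ commuting with $C$, such that:

1. $\tilde P$ contains a property (T) factor $P$ with $P'\cap M=C$;
2. each $\beta\in\operatorname{Aut}(B,\mathcal T)$ extends to some $\beta^M\in\operatorname{Aut}(M)$ fixing $\tilde P$ pointwise;
3. every automorphism of $M$ has the form $\operatorname{Ad}w\circ\beta^M$.

The map $\beta\mapsto\beta^M$ is then a continuous homomorphism. It sends $\operatorname{Ad}u$ to $\operatorname{Ad}u$ for $u\in\mathcal U(C)$.

**Proof.** *Step 1: encoding $\mathcal T$ by a locally finite group.* We use the following observation twice.

> If a projection $f$ commutes with $C$ and $E_C(f)=1/3$, then any automorphism preserving $C$ and $Cf+C(1-f)$ fixes $f$.

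Indeed, the image of $f$ is $zf+z'(1-f)$ for central projections $z,z'\in C$. Applying $E_C$ gives $z+2z'=1$, so $z=1$ and $z'=0$.

Put $B^\flat=M_3(\mathbb C)\otimes B$. Let $(B_j)_j$ list the following subalgebras, all of which contain $C$:

- $C$ and $B$;
- $Cf+C(1-f)$, for finitely many rank one projections $f$ spanning $M_3(\mathbb C)$;
- $\{\operatorname{diag}(x,\theta(x),y):x\in B_\theta,\ y\in B\}$, for $\theta\in\mathcal T$.

By the observation, the automorphisms of $B^\flat$ preserving every $B_j$ are exactly the $\mathrm{id}\otimes\beta$ with $\beta\in\operatorname{Aut}(B,\mathcal T)$.

For each $j$ and each $i\in\mathbb N$, form $B^\flat*_{B_j}(B_j\otimes\mathbb C^2)$, where $\mathbb C^2$ is generated by a projection $f_{ji}$ of trace $1/3$. Let $B^\sharp$ be the free product of all these algebras over $B^\flat$. Freeness gives $B^\flat\cap\{f_{ji}\}'=B_j$. The algebra $E$ generated by $C$ and the $f_{ji}$ is the free product over $C$ of the algebras $Cf_{ji}+C(1-f_{ji})$.

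Let $\hat B$ be the free product over $E$ of a sequence of copies of $B^\sharp$, and identify $B^\sharp$ with the first copy. The locally finite group $\Lambda=\Lambda_1\times\Lambda_2$ acts on $\hat B$ as follows. The group $\Lambda_1$ consists of the finitary permutations of the copies. The group $\Lambda_2$ consists of the finitary permutations of the pairs $(j,i)$ that preserve $j$, acting on all copies at once.

Suppose that a group permutes the factors of an amalgamated free product, fixing some and having infinite orbits on the others. The orthogonal decomposition into reduced words shows that the fixed algebra is generated by the amalgam and the fixed factors. Hence $\hat B^\Lambda=C$, and each of
$$B^\sharp,\qquad E,\qquad B^\flat,\qquad Cf_{ji}+C(1-f_{ji})$$
is the fixed algebra of a subgroup of $\Lambda$.

An automorphism of $\hat B$ commuting with $\Lambda$ therefore fixes all $f_{ji}$ and preserves $B^\flat$ and all $B_j$. It restricts to $\mathrm{id}\otimes\beta$ for some $\beta\in\operatorname{Aut}(B,\mathcal T)$, and it is determined by $\beta$. Conversely, every such $\beta$ extends, by functoriality of amalgamated free products. So the centralizer of $\Lambda$ in $\operatorname{Aut}(\hat B)$ is $\operatorname{Aut}(B,\mathcal T)$.

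*Step 2: the factor.* Take an outer action of $\Lambda$ on the hyperfinite II₁ factor $R_0$. Put
$$R=R_0\rtimes\Lambda,\qquad N=(R_0\bar\otimes\hat B)\rtimes\Lambda.$$
Then $R$ is the hyperfinite II₁ factor, and $R\bar\otimes C\subset N$.

Choose $P$ from (Q3) that embeds into no corner of a matrix algebra over $N$. This is possible by the following separability argument of Ozawa [Oz]. Suppose that all the factors embed. By Shalom's theorem, every property (T) group is a quotient of a finitely presented one. So uncountably many of the groups are quotients of one property (T) group $\Pi$. We get representations $\pi_i:\Pi\to\mathcal U(p_iM_n(N)p_i)$ generating the respective factors, and we may assume that $n$ is fixed and $\tau(p_i)$ is bounded below. By separability, for some $i\ne j$ the vector $p_ip_j$ is as close to invariant under $\pi_i(g)\,\cdot\,\pi_j(g)^*$, on a Kazhdan set, as we wish. The polar part of a nonzero invariant vector then gives an isomorphism between the two factors, a contradiction.

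Embed $R\subset P$ as in (Q4), and set
$$M=(P\bar\otimes C)*_{R\bar\otimes C}N.$$
By (Q4) and the reduced word decomposition, $L^2(M)\ominus L^2(N)$ is a sum of $N$-bimodules of the form $L^2(N)\otimes_C\mathcal H$. As an $R_0$-bimodule it is thus contained in a multiple of the coarse bimodule. Hence
$$R_0'\cap M=R_0'\cap N=\hat B,\qquad P'\cap M=\hat B^\Lambda=C.$$
Since $C\cap B'=\mathbb C$, the algebra $M$ is a factor.

Let $\tilde P$ be generated by $P$, $M_3(\mathbb C)$ and the $f_{ji}$. It commutes with $C$, and together with $B$ it generates $M$. Assertion 1 holds, and assertion 2 follows from Step 1. An automorphism fixing $P$ pointwise preserves $R_0'\cap M=\hat B$ and commutes there with $\Lambda$, so it is some $\beta^M$. It remains to show that every $\alpha\in\operatorname{Aut}(M)$ agrees on $P$ with an inner automorphism.

*Step 3: two facts.* The algebra $R\bar\otimes C$ has the Haagerup property, so $P$ does not embed into its amplifications. Thus (Q5)(b) applies to every copy of $P$ in an amplification of $P\bar\otimes C$. In particular:

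**(F1)** Every $P$-$P$-subbimodule of $L^2(M)$ of finite right dimension lies in $L^2(P\bar\otimes C)$, and so is a multiple of $L^2(P)$.

We also have:

**(F2)** Every subfactor $Q\cong P$ of a corner of $M$ satisfies $Q\prec_M P$.

To see this, note that $Q\prec_M P\bar\otimes C$ by (Q5)(a) and the choice of $P$. So $L^2(M)$ contains the bimodule of some $\psi:Q\to pM_n(P\bar\otimes C)p$. Let $\phi_k\to\mathrm{id}$ be trace preserving unital completely positive maps on $C$ that are compact on $L^2(C)$. By property (T), $\mathrm{id}\otimes\phi_k\to\mathrm{id}$ uniformly in $\|\cdot\|_2$ on the unit ball of $\psi(Q)$. Compactness and Popa's intertwining criterion give $\psi(Q)\prec P$ inside $M_n(P\bar\otimes C)$. Hence the bimodule of $\psi$ contains a nonzero $Q$-$P$-subbimodule of finite right dimension.

*Step 4: intertwiners.* Let
$$X=\{w\in M:\alpha(x)w=wx\text{ for all }x\in P\}.$$
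We claim that $qX\ne0$ for every nonzero projection $q\in\alpha(C)$.

By (F2), choose $\psi:P\to pM_n(P)p$ and $0\ne v\in qM_{1,n}(M)p$ with $\alpha(x)v=v\psi(x)$. We may take $p$ to be the support of $E_{M_n(P)}(v^*v)$. Then the $P$-bimodule $H(\psi)=p(\mathbb C^n\otimes L^2P)$ embeds into $qL^2(M)$, where $P$ acts on the left through $\alpha$.

Consider all rows $v'$ over $M$ satisfying $xv'=v'\alpha(\psi'(x))$ for some homomorphism $\psi'$ of $P$ into an amplification of $P$. Their left supports lie in $C$. The supremum of these supports is $1$, by (F2) applied to $\alpha^{-1}(Pq')$ for nonzero projections $q'\in C$. Choose $v'$ with $z=v(1_n\otimes v')\ne0$. Then
$$x\,\alpha^{-1}(z)=\alpha^{-1}(z)\,(\mathrm{id}\otimes\psi')\psi(x)\qquad(x\in P).$$
By (F1), $H(\psi)\otimes_PH(\psi')$ contains $L^2(P)$.

View a nonzero central vector in this tensor product as a right $P$-linear operator $\overline{H(\psi')}\to H(\psi)$. Its polar part identifies nonzero subbimodules of these two bimodules. So $H(\psi)$ has a nonzero subbimodule of finite left and right dimension. After cutting down $p$, we may assume that $\psi(P)\subset pM_n(P)p$ is irreducible and has finite index.

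By (Q5)(b), $v^*v\in p\otimes C$. Therefore $y\mapsto\alpha^{-1}(vyv^*)$ is a nonzero multiple of an isometric embedding of the $\psi(P)$-bimodule $L^2(pM_n(P)p)$ into the $P$-bimodule $L^2(M)$. By (F1), the former is a multiple of the trivial bimodule. Irreducibility makes the multiplicity one, so $\psi$ is onto. Since $P$ has trivial fundamental group and trivial outer automorphism group, $H(\psi)\cong L^2(P)$. The polar part of a central vector proves the claim.

Now take a maximal partial isometry $w\in X$. Put $q=1-ww^*\in\alpha(C)$ and $q_0=1-w^*w\in C$. Maximality gives $qXq_0=0$. Suppose $q\ne0$, so that $q_0\ne0$, and take $0\ne y\in qX$.

- If $C$ is a factor, then $yCq_0\ne0$, a contradiction.
- If $C$ is abelian, then $yw^*\in\alpha(C)$ gives $yw^*=qyw^*=yw^*q=0$. So $y=yq_0$, again a contradiction.

Thus $w$ is unitary, and assertion 3 follows. ∎

## 4. Dividing by a countable normal subgroup

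**Definition 4.1.** A *symmetry group* is a Polish group isomorphic to
$$K=\{k\in\operatorname{Aut}(A):k\otimes k\in\operatorname{Aut}(A\bar\otimes A,\mathcal S)\}$$
for a tracial von Neumann algebra $A$ and a structure $\mathcal S$ on $A\bar\otimes A$.

Such a group is a closed subgroup of $\mathcal U(L^2A)$. The centralizer of any subgroup of $\operatorname{Aut}(A)$ is a symmetry group, since the subgroup may be replaced by a countable dense one.

**Theorem 4.2.** Let $K$ be a symmetry group and $D$ a countable normal subgroup with the Haagerup property. Assume one of the following.

- **(i)** $D$ is discrete in $K$, and is abelian or ICC.
- **(ii)** For every identity neighbourhood $U\subset K$, there are a non-inner-amenable subgroup $D_0<D$ and a sequence $g_r\in D\cap U$ centralizing $D_0$ such that, for each $x\in D\setminus D_0$, the elements $g_rxg_r^{-1}$ are pairwise distinct for large $r$.

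Then $\overline{\operatorname{Out}}(M)\cong K/\overline D$ for a II₁ factor $M$. In case (i), $M$ is full.

Here non-inner-amenability means that conjugation on $\ell^2(D_0\setminus\{e\})$ has no almost invariant vectors. Condition (ii) thus implies that $D$ is ICC.

**Proof.** *Step 1: construction.* The centralizer in $K$ of each $d\in D$ is closed and has countable index, so it is open. Hence $K$ acts continuously on $\hat A=A\bar\otimes L(D)$, sending the canonical unitaries $\lambda_d$ to $\lambda_{kdk^{-1}}$. Put
$$B=(\hat A\bar\otimes\hat A)\rtimes D,$$
for the diagonal action. Let $C\cong L(D)$ be generated by the implementing unitaries $u_d$. We identify $\hat A$ with the first tensor leg.

Each $k\in K$ defines $\tilde k\in\operatorname{Aut}(B)$, acting diagonally and by $u_d\mapsto u_{kdk^{-1}}$. For $d\in D$ we have $\tilde d=\operatorname{Ad}u_d$. For $c=\sum_d c(d)u_d\in L^2(C)$ and $a\in A$,
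$$\|ca-k(a)c\|_2^2=\sum_d|c(d)|^2\,\|d(a)-k(a)\|_2^2.\tag{4.1}$$
In particular, $C\cap B'=\mathbb C$.

Let $\mathcal T_0$ be the following $K$-equivariant structure on $\hat A\bar\otimes\hat A$:

- the identity maps of $\mathbb C$, $A$, $L(D)$ and $\hat A$, in the first leg;
- the tensor flip;
- the members of $\mathcal S$;
- the comultiplication $\lambda_d\otimes1\mapsto\lambda_d\otimes\lambda_d$.

Extend each member to the crossed product of its domain by $D$, fixing $C$. Obtain $\mathcal T$ by adding the automorphism
$$\omega(\lambda_d)=\lambda_d^{-1}u_d,\qquad\omega(u_d)=u_d$$
of $L(D)\rtimes D$. It is the flip of $L(D\times D)$ under $\lambda_d\mapsto(d,e)$, $u_d\mapsto(d,d)$.

Every $\tilde k$ lies in $\operatorname{Aut}(B,\mathcal T)$. Let $M$ be given by Proposition 3.1. We obtain a continuous homomorphism
$$\Theta:K\to\overline{\operatorname{Out}}(M),\qquad k\mapsto[\tilde k^M].$$

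*Step 2: the kernel and fullness.* Clearly $\overline D\subset\ker\Theta$. Conversely, suppose $\operatorname{Ad}v_n\to\tilde k^M$. The $v_n$ asymptotically commute with $P$, so property (T) gives $\|v_n-E_C(v_n)\|_2\to0$. Applying (4.1) to $E_C(v_n)$ shows that $k\in\overline D$.

In case (i), discreteness and (4.1) give a finite set $F\subset\mathcal U(A)$ and $\kappa>0$ such that
$$\sum_{a\in F}\|[a,c]\|_2^2\ge\kappa\|c-\tau(c)\|_2^2\qquad(c\in L^2C).\tag{4.2}$$
Central sequences of $M$ lie asymptotically in $C$ by property (T), so they are trivial. Thus $M$ is full in this case.

It remains to prove that $\Theta$ is onto. Fix $\beta\in\operatorname{Aut}(B,\mathcal T)$.

*Step 3: a commuting family.* This step is modelled on the de Finetti–Størmer theorem. For $a,b\in\hat A$, define a bounded operator on $L^2(C)$ by
$$\Phi(b,a)c=E_C(b\,c\,\beta(a)).$$
Its adjoint is $\Phi(b^*,a^*)$.

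Write $a^{(1)},a^{(2)}$ for the copies of $a$ in the two legs, and $B^{(1)},B^{(2)}$ for the crossed products of the legs by $D$. These algebras are preserved by $\beta$ and form a commuting square over $C$. Since $\beta$ commutes with the flip, $\Phi$ may be computed in either leg. Therefore
$$\Phi(b,a)\Phi(b',a')c=E_C\big(b^{(1)}b'^{(2)}\,c\,\beta(a'^{(2)}a^{(1)})\big).$$
The legs commute, so applying the flip shows that the right side is symmetric in $(b,a)$ and $(b',a')$. Hence the $\Phi(b,a)$ generate a commutative C\*-algebra.

Choose an orthonormal basis $(a_i)$ of $L^2(\hat A)$ inside $\hat A$. Both $a\otimes c\mapsto ac$ and $a\otimes c\mapsto c\beta(a)$ define unitaries
$$L^2(\hat A)\otimes L^2(C)\to L^2(B^{(1)}).$$
The operator matrix comparing them is $\Phi_{ij}=\Phi(a_i^*,a_j)$, which is therefore unitary.

The countably many unitarity relations hold almost everywhere for the joint spectral measure of the $\Phi_{ij}$. So some character $\chi$ of $C^*(1,\Phi_{ij})$ makes $\eta=(\chi(\Phi_{ij}))$ a unitary operator on $L^2(\hat A)$. Choose unit vectors $c_n\in L^2(C)$ with $\|(\Phi_{ij}-\eta_{ij})c_n\|_2\to0$ for all $i,j$. Then $\langle c_n\beta(a),\eta(a)c_n\rangle\to\|a\|_2^2$, and both vectors have norm $\|a\|_2$. Thus
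$$\|c_n\beta(a)-\eta(a)c_n\|_2\to0\qquad(a\in\hat A).\tag{4.3}$$

*Step 4: $\eta$ comes from $K$.* For $a,b\in\hat A$,
$$\|b\eta(a)\|_2=\lim_n\|bc_n\beta(a)\|_2\le\|a\|\,\|b\|_2.$$
So $\eta(a)\in\hat A$ and $\|\eta(a)\|\le\|a\|$.

For $x,y\in B$, write $x\rightsquigarrow y$ if $\|c_n\beta(x)-yc_n\|_2\to0$. This relation respects sums and products. It is preserved by each $\theta\in\mathcal T$ whose domain contains $x$ and $y$. For $x\in\hat A\bar\otimes\hat A$ we have
$$\|xc_n\|_2=\|c_n\beta(x)\|_2=\|x\|_2.$$
In particular, an element is related to at most one $y\in\hat A\bar\otimes\hat A$.

It follows that $\eta$ is unital and multiplicative. Being contractive and $\|\cdot\|_2$-isometric, it sends unitaries to unitaries. It is therefore a trace preserving $*$-homomorphism with $L^2$-dense range, that is, an automorphism. Using the flip, products and $\|\cdot\|_2$-density, we obtain
$$x\rightsquigarrow(\eta\otimes\eta)(x)\qquad(x\in\hat A\bar\otimes\hat A).$$

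Let $E$ be the domain of some $\theta\in\mathcal T_0$. Both $L^2(E\rtimes D)$ and its orthogonal complement are $\beta$-invariant $C$-bimodules. So $\eta\otimes\eta$ preserves both $E$ and $E^\perp$. Applying $\theta$ to the last relation shows that $\eta\otimes\eta$ commutes with $\theta$.

Consequently $\eta=k\otimes\delta$ with $k\in K$. Here $\delta$ commutes with comultiplication, so it is induced by an automorphism $\delta$ of $D$. Apply $\omega$ to $\lambda_d\rightsquigarrow\lambda_{\delta(d)}$ and multiply the two relations. This gives $u_d\rightsquigarrow u_{\delta(d)}$. For $a\in A$, the element $d(a)=u_dau_{d^{-1}}$ is now related to both $k(d(a))$ and $\delta(d)(k(a))$. Hence $\delta(d)=kdk^{-1}$.

Replace $\beta$ by $\tilde k^{-1}\beta$ and $c_n$ by $\tilde k^{-1}(c_n)$. Then $x\rightsquigarrow x$ for $x\in\hat A\bar\otimes\hat A$ and for $x=u_d$. We finish by showing that $\alpha=\beta^M$ is approximately inner.

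*Step 5: from generators to all of $M$.* The $c_n$ may concentrate on small projections, so we must average before using (Q2). For $g,g'\in D$, put
$$c_n^{g,g'}=u_g\,c_n\,\alpha(u_{g'}).$$
Let $\mathcal M$ be the weakly dense $*$-algebra generated by $\tilde P$, $\hat A\bar\otimes\hat A$ and the $u_d$. For $x\in\mathcal M$ and $\varepsilon>0$, there is a symmetric identity neighbourhood $U\subset K$ with
$$\limsup_n\ \sup_{g,g'\in D\cap U}\|c_n^{g,g'}\alpha(x)-xc_n^{g,g'}\|_2\le\varepsilon.\tag{4.4}$$
It suffices to check this on generators. For $x\in\tilde P$ the expression vanishes. For $x=u_d$, take $U$ inside the centralizer of $d$. For $x\in\hat A\bar\otimes\hat A$, it is at most
$$\|c_n\alpha(x)-xc_n\|_2+\|\tilde g(x)-x\|_2+\|\tilde g'(x)-x\|_2.$$

The elements $h_n=c_nc_n^*$ and $h_n'=\alpha^{-1}(c_n^*c_n)$ of $L^1(C)$ are positive and have trace one. They asymptotically commute in $\|\cdot\|_1$ with each $u_d$ and each unitary of $A$. We claim that for every $U$ there are convex combinations
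$$\bar h_n\in\operatorname{conv}\{u_gh_nu_g^*:g\in D\cap U\}\quad\text{with}\quad\|\bar h_n-1\|_1\to0,\tag{4.5}$$
and likewise for $h_n'$.

In case (i), the Powers–Størmer inequality and (4.2), applied to $h_n^{1/2}$, already give $h_n\to1$.

In case (ii), for every $h\in L^1(C)$ the Cesàro averages of $u_{g_r}hu_{g_r}^*$ converge in $L^1$ to $E_{L(D_0)}(h)$. It suffices to check this for $h=u_x$, where it follows from the hypothesis. The elements $E_{L(D_0)}(h_n)$ asymptotically commute with $D_0$. By Powers–Størmer and non-inner-amenability, they converge to $1$. This proves (4.5).

Now let $w_1,\dots,w_m\in\mathcal U(M)$ and $\varepsilon>0$. Choose contractions $x_j\in\mathcal M$ with $\|w_j-x_j\|_2\le\varepsilon$, and choose $U$ satisfying (4.4) for all $x_j$. Pick $g$ and $g'^{-1}$ independently at random, with the weights given by (4.5) for $h_n$ and $h_n'$. Put $c=c_n^{g,g'}$.

The expectations of $cc^*$ and $c^*c$ tend to $1$ in $L^1$. So for large $n$, both $\mathbb E\|(w_j-x_j)c\|_2^2$ and $\mathbb E\|c\,\alpha(w_j-x_j)\|_2^2$ are at most $2\varepsilon^2$. Together with (4.4), this gives
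$$\mathbb E\sum_j\|c\alpha(w_j)-w_jc\|_2^2\le24m\varepsilon^2$$
for large $n$. By (Q2), $\alpha$ is approximately inner. Thus $\Theta$ is onto. ∎

**Proof of Theorem B.** A discrete subgroup of a Polish group is countable and closed, so the first assertion is Theorem 4.2(i).

For the second, [Va, Theorem C(ii)] states that the centralizer of any group of nonsingular transformations of a standard probability space is a centralizer group. Let the finitely supported translations act on $\mathbb R^{\mathbb N}$ with the standard Gaussian measure. If $T$ commutes with them, then $T(x)-x$ is constant by the zero–one law. By the Cameron–Martin theorem, the centralizer is therefore $\ell^2_{\mathbb R}$. By [Ba], this group has a discrete subgroup $D$ such that $\ell^2_{\mathbb R}/D$ has no nontrivial continuous unitary representation. Apply the first assertion. ∎

## 5. Every Polish group is such a quotient

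### 5.1. A family of symmetry groups

Let $W$ be countably infinite, $S<\operatorname{Sym}(W)$ closed, and $\varphi:W\to[0,1/2]$. Write $s\varphi=\varphi\circ s^{-1}$ and put
$$K(S,\varphi)=\{s\in S:s\varphi-\varphi\in\ell^2(W)\}.$$
The map $s\mapsto(s\varphi-\varphi,s)$ identifies this with a closed subgroup of $\ell^2(W)\rtimes S$. We give it that Polish topology.

**Lemma 5.1.** $K(S,\varphi)$ is a symmetry group.

**Proof.** We may assume that $S$ consists of the permutations commuting with a countable family of maps $p:W\to W$, including the identity. To arrange this, replace $W$ by $\bigsqcup_{n\ge0}W^n$ and extend $\varphi$ by zero. Use the constant map to the empty tuple, the coordinate projections, and the identity maps of the $S$-orbits. Wherever one of these is undefined, let its value be the empty tuple. A permutation commuting with all of them acts diagonally and preserves all orbits on tuples, so it belongs to $S$.

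Let $A_1=\bigotimes_WM_2(\mathbb C)$, and write $x_w$ for $x$ in position $w$. Let $h=\operatorname{diag}(1,-1)$. The $h_w$ generate $A_0=L(\bigoplus_W\mathbb Z/2)$.

Let $H<SU(2)/\{\pm1\}$ be the icosahedral group. It is perfect and generated by involutions. Write $g_t=e^{ith}ge^{-ith}$, and let $H$ act on $A_1$ by $\bigotimes_w\operatorname{Ad}g_{\varphi(w)}$. Put $A=A_1\rtimes H$, with implementing unitaries $V_g$. Identify $A$ with the first leg of $A\bar\otimes A$, and take the following structure:

- marks on $A_1$, and on $A_1+A_1V_g$ for each involution $g$;
- the automorphisms $\bigotimes_w\operatorname{Ad}u$ of $A_1$, for $u$ in a countable dense subgroup of $SU(2)$;
- the embeddings $A_0\to A_0\bar\otimes A_0$ given by $h_w\mapsto h_w\otimes h_{p(w)}$.

Let $k$ be a symmetry of this structure. For $p=\mathrm{id}$ the last map is comultiplication, so $k(h_w)=\prod_{w'\in F}h_{w'}$ for a finite set $F$. Choose $u$ in the dense subgroup with $r=\tau(huhu^*)\in(0,1)$. Commutation with $\bigotimes\operatorname{Ad}u$ gives $r=r^{|F|}$, so $|F|=1$.

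Thus $k(h_w)=h_{s(w)}$ for a permutation $s$. This permutation commutes with all $p$, so $s\in S$. Since $1$ and the conjugates of $h$ span $M_2(\mathbb C)$, we have $k(x_w)=x_{s(w)}$ for all $x$.

The marks give $k(V_g)=v_gV_g$ with $v_g\in\mathcal U(A_1)$, first for involutions and then for all $g$. Necessarily
$$\operatorname{Ad}v_g=\bigotimes_w\operatorname{Ad}y_w(g),\qquad y_w(g)=g_{s\varphi(w)}\,g_{\varphi(w)}^{-1}\in SU(2).$$
The matrix $y_w(g)$ does not depend on the lift of $g$ to $SU(2)$, and
$$\tau(y_w(g))=1-2|g_{12}|^2\sin^2\big(s\varphi(w)-\varphi(w)\big)>0.$$
A product automorphism $\bigotimes\operatorname{Ad}y_w$ is inner exactly when $\sum_w(1-|\tau(y_w)|)<\infty$. Some $g$ has $g_{12}\ne0$, so $s\in K(S,\varphi)$. If $s=e$, then $g\mapsto v_g$ is a scalar character of $H$, and $k=\mathrm{id}$.

Conversely, let $s\in K(S,\varphi)$. The products $v_g=\bigotimes_wy_w(g)$ converge in $\|\cdot\|_2$ and satisfy the cocycle identity, coordinate by coordinate. They define a symmetry $k_s$ inducing $s$. The formula $\tau(v_g)=\prod_w\tau(y_w(g))$ shows that the bijective homomorphism $s\mapsto k_s$ is continuous. ∎

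### 5.2. The cube complex

We use the following standard facts [Sa, Wi].

- A connected cube complex with flag links has CAT(0) universal cover. A connected subcomplex whose links are full subcomplexes is $\pi_1$-injective.
- In a CAT(0) cube complex, each hyperplane defines two half-spaces. A geodesic edge path crosses exactly the hyperplanes separating its endpoints, once each.
- The endpoints, on a given side, of the edges dual to a hyperplane form a convex set of vertices.
- Any three vertices have a median. It lies on a geodesic between each two of them, and in each half-space containing two of them.

**Theorem 5.2.** Every Polish group $G$ is isomorphic to $K/\overline D$, where $K=K(S,\varphi)$ and $D$ is a countable normal subgroup with the Haagerup property satisfying condition (ii) of Theorem 4.2.

**Proof.** Fix a compatible left invariant metric $d_G\le1$ and a countable dense subgroup $\Gamma<G$.

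*Step 1: construction.* We build countable cube complexes $Z_0\subset Z_1\subset\cdots$ with vertex set $\Gamma$. Each has a $\Gamma$-action and an invariant family of finite connected subcomplexes, called *blocks*. Start with $Z_0=\Gamma$, whose blocks are the vertices. A *piece* is a finite connected union of blocks containing the vertex $e$.

To obtain $Z_{n+1}$, attach the following for every piece $L$ of $Z_n$.

- For each $(a,b)\in\Gamma^2$, attach a *cylinder* $L\times[0,1]$ by $(z,0)\mapsto az$ and $(z,1)\mapsto bz$. Its image is a new block. Its *vertical* edges $\{x\}\times[0,1]$ all get the weight $\max_{x\in L\cap\Gamma}d_G(ax,bx)$.
- For each $a\in\Gamma$, attach an oriented loop of weight $0$ at $a$, called a *marker*. Its union with $aL$ is a new block.

The group $\Gamma$ acts by left translation on the indices $(a,b)$ and $a$. Put $Z=\bigcup_nZ_n$. The complex $Z_n$ is connected for $n\ge1$, and every finite subcomplex of $Z$ lies in a piece.

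By induction, a union of blocks containing a cell contains the whole block with which that cell was created. Every cube of dimension at least two was created in a cylinder, and has a vertical edge of that cylinder at each corner. So the links of a union of blocks are full subcomplexes.

Passing from $Z_n$ to $Z_{n+1}$ thus changes each link by coning off full subcomplexes and adding isolated points. Hence all links are flag. The universal cover $Y$ of $Z$ is CAT(0), and connected unions of blocks are $\pi_1$-injective.

Fix a vertex $y_0\in Y$ over $e$. Let $\tilde\Gamma$ be the group of all lifts of elements of $\Gamma$. It acts simply transitively on the vertices of $Y$. The projection $\pi:\tilde\Gamma\to\Gamma$ has kernel $D=\pi_1(Z,e)$.

For a piece $L$, let $\tilde L$ be the component of its preimage containing $y_0$, and put $D_L=\pi_1(L,e)<D$. The group $D_L$ acts properly and cocompactly on the CAT(0) cube complex $\tilde L$, so it has the Haagerup property. So does the directed union $D$ of these groups (see [CCJJV]).

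Weights are $\Gamma$-invariant and agree on opposite sides of squares. They define $\tilde\Gamma$-invariant weights $\ell\le1$ on the hyperplanes of $Y$. Let $|\gamma|$ be the total weight of the hyperplanes separating $y_0$ from $\gamma y_0$. The weight of an edge of $Z$ dominates the $d_G$-distance between its endpoints. Following a geodesic gives
$$d_G(e,\pi(\gamma))\le|\gamma|.\tag{5.1}$$

*Step 2: stabilizers.* For each piece $L$, let $m_L$ be the first marker attached for $L$ at $e$. Let $\tilde m_L$ be its lift starting at $y_0$, and let $\mathfrak h_L$ be the half-space dual to $\tilde m_L$ that contains $y_0$. Let $\tilde\Gamma_L$ be the stabilizer of $\mathfrak h_L$. We prove three facts.

**(a)** *The orbit $\tilde\Gamma_Ly_0$ is convex.*

In any square, the side opposite a marker is a $\Gamma$-translate of it, with the same orientation. So every edge dual to $\mathfrak h_L$, oriented away from $\mathfrak h_L$, is a $\tilde\Gamma_L$-translate of $\tilde m_L$. The orbit is thus the set of initial vertices of these edges, which is convex.

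**(b)** *The group $\tilde\Gamma_L$ centralizes $D_L$ and fixes each half-space dual to an edge of $\tilde L$.*

By the proof of (a), $\tilde\Gamma_L$ is generated by the elements $t$ for which $\tilde m_L$ and $t\tilde m_L$ are opposite sides of a square. Such a square projects to $f\times[0,1]$ in a cylinder with data $(L',a,b)$. After possibly reversing the interval, we have $af=m_L$ and $\pi(t)=ba^{-1}$.

Since $L'$ contains the marker $f$, it contains its block, and hence $a^{-1}L$. The subcylinder $a^{-1}L\times[0,1]$ lifts to a $D_L$-equivariant cubical homotopy $\tilde L\times[0,1]\to Y$ from the inclusion to $t|_{\tilde L}$. So each oriented edge of $\tilde L$ is parallel to its $t$-translate. Equivariance gives $tgy_0=gty_0$ for $g\in D_L$, and therefore $tg=gt$.

**(c)** *Every $g\in\Gamma$ has a lift $t\in\tilde\Gamma_L$ with $|t|=\max_{x\in L\cap\Gamma}d_G(x,gx)$.*

Use a cylinder with data $(L\cup m_L,e,g)$, and let $ty_0$ be the endpoint of the lifted vertical edge at $e$. The square $m_L\times[0,1]$ shows that $t\in\tilde\Gamma_L$.

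*Step 3: the Polish group.* Let $W$ be the disjoint union of $D$ and the set of half-spaces of $Y$. The group $\tilde\Gamma$ acts faithfully on $W$, by conjugation on $D$. Let $S$ be its closure in $\operatorname{Sym}(W)$. Passing to limits gives $sds^{-1}=s(d)$ for $s\in S$ and $d\in D$. So $D$ is normal in $S$.

Let $o$ be the set of half-spaces containing $y_0$. Define $\varphi(\mathfrak h)=\frac12\sqrt{\ell(\mathfrak h)}$ for $\mathfrak h\in o$, and $\varphi=0$ elsewhere. Put $K=K(S,\varphi)$.

Elements of $S$ preserve weights and complementation of half-spaces. Let $\Delta(s)$ be the set of hyperplanes at which $so$ and $o$ choose different sides, and let $|s|$ be its total weight. This extends the previous definition. We have
$$|s|=2\|s\varphi-\varphi\|_2^2,\qquad |s^{-1}s'|=\ell\big(\Delta(s)\,\triangle\,\Delta(s')\big).$$
In particular, $\tilde\Gamma\subset K$.

The stabilizer $S_L$ of $\mathfrak h_L$ in $S$ is open and is the closure of $\tilde\Gamma_L$. By (b), the $S_L$ form a basis of identity neighbourhoods in $S$. So the sets
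$$U(L,\varepsilon)=\{s\in S_L:|s|<\varepsilon\}$$
form such a basis in $K$.

We claim that $\tilde\Gamma$ is dense in $K$. Fix $s\in K$, $L$ and $\varepsilon$. After multiplying on the left by an element of $\tilde\Gamma$, we may assume $s\in S_L$. Choose a finite set $F\subset\Delta(s)$ with $\ell(\Delta(s)\setminus F)<\varepsilon$.

Take $\gamma_n\in\tilde\Gamma_L$ converging to $s$ in $S$. Then $\Delta(\gamma_n)\to\Delta(s)$ pointwise. Fix $n$ with $F\subset\Delta(\gamma_n)$. Since $\Delta(\gamma_n)$ is finite, for large $m$ we have
$$F\subset\Delta(\gamma_n)\cap\Delta(\gamma_m)\subset\Delta(s).$$
By (a), the median of $y_0,\gamma_ny_0,\gamma_my_0$ is $\gamma y_0$ for some $\gamma\in\tilde\Gamma_L$. It satisfies $\Delta(\gamma)=\Delta(\gamma_n)\cap\Delta(\gamma_m)$. Hence $\gamma^{-1}s\in U(L,\varepsilon)$, proving density.

By (5.1), $\pi$ extends continuously to $K$ and induces a homomorphism $K/\overline D\to G$. By (c), the homomorphism $\Gamma=\tilde\Gamma/D\to K/\overline D$ is continuous for the topology of $G$, so it extends to $G$. These two maps are mutually inverse on dense subgroups. Therefore $K/\overline D\cong G$.

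*Step 4: condition (ii).* Given $U(L,\varepsilon)$, let $L'=L\cup m_L\cup m'$, where $m'$ is a later marker for $L$ at $e$. Then
$$D_0:=D_{L'}\cong D_L*\mathbb Z*\mathbb Z.$$
This is a free product of two infinite groups, so it is not inner amenable.

For large $r$, let $g_r\in D$ be the vertical loop at $e$ in the cylinder $(L',e,e)$ attached to $Z_r$. It centralizes $D_0$. As in (c), $g_r\in\tilde\Gamma_L$ and $|g_r|=0$.

The union of $Z_r$ and this cylinder is $\pi_1$-injective. Its fundamental group is the HNN extension of $\pi_1(Z_r)$ in which the stable letter $g_r$ centralizes $D_0$. By Britton's lemma,
$$g_rxg_r^{-1}\in\pi_1(Z_{r+1})\setminus\pi_1(Z_r)\qquad\text{for }x\in\pi_1(Z_r)\setminus D_0.$$
So for fixed $x\notin D_0$, these conjugates are eventually pairwise distinct. ∎

**Proofs of Theorem A and Corollary D.** Theorem A follows from Theorem 5.2, Lemma 5.1 and Theorem 4.2(ii). For Corollary D, the symmetry group $K$ of Theorem 5.2 is a closed subgroup of $\mathcal U(\ell^2)$. By Theorem B with the trivial normal subgroup, it is the outer automorphism group of a full II₁ factor. ∎

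## 6. The obstruction: proof of Theorem C

Let $M$ be full. For a probability measure $\mu$ on $\mathcal U(M)$ and $\alpha,\beta\in\operatorname{Aut}(M)$, put
$$T_{\alpha,\beta}\,\xi=\int\alpha(u)\,\xi\,\beta(u)^*\,d\mu(u),\qquad T_\alpha=T_{\alpha,\mathrm{id}}.$$
These maps are contractions for both $\|\cdot\|_2$ and the operator norm. Let $P_0$ be the projection of $L^2(M)$ onto $\mathbb C1$, and let $\delta=1/100$.

Take a countable $\|\cdot\|_2$-dense subgroup of $\mathcal U(M)$ containing the unitaries of (Q1), and a symmetric probability measure on it that charges every element. Let $\mu$ be a sufficiently high even convolution power of this measure. Then all $T_{\alpha,\beta}$ are positive operators on $L^2(M)$, and $\|T_{\alpha,\alpha}-P_0\|\le\delta$ for all $\alpha$.

The formula $\rho(\alpha,\beta)^2=\int\|\alpha(u)-\beta(u)\|_2^2\,d\mu$ defines a compatible left invariant metric on $\operatorname{Aut}(M)$. The quotient metric on $\operatorname{Out}(M)$ is
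$$\bar\rho(\alpha,\beta)^2=\inf_{v\in\mathcal U(M)}2\langle(1-T_{\alpha,\beta})v,v\rangle.$$

*Step 1: two estimates.* For unitaries $a,b$ and $\xi,\zeta\in L^2(M)$, polar decomposition and Cauchy–Schwarz give
$$|\langle a\xi b^*,\zeta\rangle|\le\langle a|\xi^*|a^*,|\zeta^*|\rangle^{1/2}\,\langle b|\xi|b^*,|\zeta|\rangle^{1/2}.$$
Integrating and using the spectral gap, we obtain
$$|\langle T_{\alpha,\beta}\xi,\zeta\rangle|\le\|\xi\|_1\|\zeta\|_1+\delta\,(\|\xi\|_2^2-\|\xi\|_1^2)^{1/2}(\|\zeta\|_2^2-\|\zeta\|_1^2)^{1/2}.\tag{6.1}$$

Let $\xi$ be a unit vector with $\langle T_{\alpha,\beta}\xi,\xi\rangle=1-\varepsilon$. By (6.1), $1-\|\xi\|_1^2\le2\varepsilon$. Write $\xi=v|\xi|$ with $v$ unitary. Then $\|\xi-v\|_2^2=2-2\|\xi\|_1\le4\varepsilon$, so $\|(1-T_{\alpha,\beta})^{1/2}v\|_2\le3\sqrt\varepsilon$. Hence
$$\|T_{\alpha,\beta}\|\le1-\bar\rho(\alpha,\beta)^2/18.\tag{6.2}$$

*Step 2: a canonical eigenvector.* Suppose $\rho(\alpha,\mathrm{id})<10^{-4}$. Cutting a unit vector $\xi$ at the spectral value $100$ of $|\xi|$ gives $\xi=\xi'+\xi''$ with
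$$\|\xi'\|_\infty\le100,\qquad\|\xi''\|_1\le0.01,\qquad\|\xi''\|_2\le1.$$
We have $\|(T_\alpha-T_{\mathrm{id}})\xi'\|_2\le0.01$. By (6.1), both $\|T_\alpha\xi''\|_2$ and $\|T_{\mathrm{id}}\xi''\|_2$ are at most $0.02$. Therefore $\|T_\alpha-P_0\|\le1/10$.

So $T_\alpha$ has a simple eigenvalue $\lambda_\alpha\ge9/10$, and the rest of its spectrum lies in $[0,1/10]$. The eigenprojection $Q_\alpha$ satisfies $\|Q_\alpha1\|_2^2\ge8/9$. Let $\xi_\alpha$ be a unit eigenvector.

The elements $x_k=\lambda_\alpha^{-k}T_\alpha^k1$ satisfy
$$\|x_k\|_\infty\le(10/9)^k,\qquad\|x_k-Q_\alpha1\|_2\le9^{-k}.$$
Since $\|x\|_8\le\|x\|_\infty^{3/4}\|x\|_2^{1/4}$ and $(10/9)^3<9$, the norms $\|x_{k+1}-x_k\|_8$ decay geometrically. So there is a universal constant $c_*$ with
$$\|\xi_\alpha\|_8\le c_*.\tag{6.3}$$

Let $V=\{[\alpha]:\bar\rho(\alpha,\mathrm{id})<10^{-4}\}$. Replacing $\alpha$ by $\operatorname{Ad}v\circ\alpha$ conjugates $T_\alpha$ by left multiplication by $v$, and replaces $\xi_\alpha$ by $v\xi_\alpha$. So the spectral statement and (6.3) hold for every representative of a class in $V$.

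Put $\nu=\sum_{k\ge1}2^{-k}\mu^{*k}$, and define
$$\Psi:V\to L^2(\nu;L^2M),\qquad\Psi[\alpha](u)=\xi_\alpha^*\,\alpha(u)\,\xi_\alpha.$$
This is independent of the representative $\alpha$ and of the phase of $\xi_\alpha$.

*Step 3: $\Psi$ is uniformly continuous.* Suppose $[\alpha],[\beta]\in V$ and $\bar\rho(\alpha,\beta)<\varepsilon$. Choose representatives with $\rho(\alpha,\beta)<\varepsilon$. By Hölder's inequality,
$$\|(T_\beta-\lambda_\alpha)\xi_\alpha\|_2\le c_*\int\|\alpha(u)-\beta(u)\|_4\,d\mu\le c_*\sqrt{2\varepsilon}.$$
The spectral gap of $T_\beta$ lets us choose phases with $\|\xi_\alpha-\xi_\beta\|_2=O(\sqrt\varepsilon)$. For each $u$,
$$\|\Psi[\alpha](u)-\Psi[\beta](u)\|_1\le2\|\xi_\alpha-\xi_\beta\|_2+c_*^2\|\alpha(u)-\beta(u)\|_2.$$
By (6.3), the $L^4$-norm of the same difference is at most $2c_*^2$. By interpolation, for each atom $u$ of $\nu$ its $L^2$-norm tends to zero with $\varepsilon$, uniformly in $\alpha$ and $\beta$. Dominated convergence gives uniform continuity.

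*Step 4: $\Psi$ has a uniformly continuous inverse.* Put $\zeta=\xi_\alpha\xi_\beta^*$, so that $\|\zeta\|_2\le c_*^2$. By traciality and (6.2),
$$\int\langle\Psi[\alpha](u),\Psi[\beta](u)\rangle\,d\mu^{*k}(u)=\langle T_{\alpha,\beta}^k\zeta,\zeta\rangle\le c_*^4\big(1-\bar\rho(\alpha,\beta)^2/18\big)^k.$$
When $\alpha=\beta$, the middle term is at least $|\tau(\zeta)|^2=1$.

Given $r\in(0,1)$, choose $k$ with $c_*^4(1-r^2/18)^k\le1/2$. Then
$$\bar\rho(\alpha,\beta)\ge r\quad\Longrightarrow\quad\|\Psi[\alpha]-\Psi[\beta]\|^2\ge2^{-k}.$$
So $\Psi$ is a uniform embedding.

Finally, no ball of $c_0$ embeds uniformly into Hilbert space [Ra]; see also [Ka]. Thus $c_0$ is not a topological subgroup of $\operatorname{Out}(M)$ when $M$ is full. When $M$ is not full, $\operatorname{Out}(M)$ is not Hausdorff, and hence not Polish. ∎

## References

- [Ba] W. Banaszczyk, *On the existence of exotic Banach–Lie groups*, Math. Ann. 264 (1983).
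- [CCJJV] P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg, A. Valette, *Groups with the Haagerup property*, Birkhäuser, 2001.
- [CIOS] I. Chifan, A. Ioana, D. Osin, B. Sun, *Wreath-like products of groups and their von Neumann algebras II: Outer automorphisms*, arXiv:2304.07457.
- [Co] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).
- [De] S. Deprez, *Explicit examples of equivalence relations and factors with prescribed fundamental group and outer automorphism group*, arXiv:1010.3612.
- [FV] S. Falguières, S. Vaes, *Every compact group arises as the outer automorphism group of a II₁ factor*, J. Funct. Anal. 254 (2008).
- [GP] S. Gao, V. Pestov, *On a universality property of some abelian Polish groups*, Fund. Math. 179 (2003).
- [Ho] C. Houdayer, *Construction of type II₁ factors with prescribed countable fundamental group*, J. Reine Angew. Math. 634 (2009).
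- [IPP] A. Ioana, J. Peterson, S. Popa, *Amalgamated free products of weakly rigid factors and calculation of their symmetry groups*, Acta Math. 200 (2008).
- [Ka] N. Kalton, *Coarse and uniform embeddings into reflexive spaces*, Q. J. Math. 58 (2007).
- [NV] S. Novac, S. Vaes, *Outer automorphism groups of III₁ factors*, arXiv:2612.03926.
- [Oz] N. Ozawa, *There is no separable universal II₁-factor*, Proc. Amer. Math. Soc. 132 (2004).
- [Po] S. Popa, *Coarse decomposition of II₁ factors*, Duke Math. J. 170 (2021).
- [PV] S. Popa, S. Vaes, *W\*-rigidity paradigms for embeddings of II₁ factors*, Comm. Math. Phys. 395 (2022).
- [Ra] Y. Raynaud, *Espaces de Banach superstables, distances stables et homéomorphismes uniformes*, Israel J. Math. 44 (1983).
- [Sa] M. Sageev, *Ends of group pairs and non-positively curved cube complexes*, Proc. London Math. Soc. 71 (1995).
- [Va] S. Vaes, *Every locally compact group is the outer automorphism group of a II₁ factor*, arXiv:2403.20299.
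- [Wi] D. Wise, *From riches to raags*, CBMS Regional Conference Series 117, AMS, 2012.
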